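\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}

\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{rmk}[lma]{Remark}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tr}{\mathrm{t}}
\newcommand{\tensProj}{\mathbin{\widehat{\otimes}}}
\newcommand{\weakStar}{weak${}^*$}
\newcommand{\Bdd}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\andSep}{\quad\text{and}\quad}

\title[Complementation in projective tensor products]{Complementation in projective tensor products of uniformly convex spaces}
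\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $2<p<\infty$, we show that every separable Banach space is isometric to a $1$-complemented subspace of $X\tensProj Y^*$, for suitable subspaces $X$ and $Y$ of $\ell_p$.
In particular, the projective tensor product of two uniformly convex spaces can contain $c_0$.
Hence the approximation property cannot be omitted from the theorem of Diestel and Uhl on the Radon--Nikod\'ym property of tensor products, even for reflexive spaces.

We also construct a subspace $W$ of $\ell_p$ with the metric approximation property such that $W\tensProj W^*$ does not have finite cotype and $\Bdd(W)$ is not a Grothendieck space.
\end{abstract}

\maketitle

\section{Introduction}

For reflexive Banach spaces $X$ and $Y$, this paper examines how much of the geometry of $X$ and $Y$ is inherited by $X\tensProj Y^*$, the predual of $\Bdd(X,Y)$.
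This predual is canonical in two senses.
Godefroy and Saphar proved that it is the only isometric one, \cite[Proposition~5.10]{GS88}, and Gardella and Thiel proved that it is the only one for which the right action of $\Bdd(X)$ is \weakStar{} continuous, \cite[Theorem~6.4]{GT16}.
Neither result needs the approximation property.

In the presence of the approximation property, much more is known.
By a theorem of Diestel and Uhl, the projective tensor product of two dual spaces with the Radon--Nikod\'ym property (RNP) has the RNP, provided that one of the two has the approximation property; see \cite[Section~VIII.4]{DU77}.
Bourgain and Pisier, \cite{BP83}, showed that some hypothesis beyond the RNP is needed: they constructed an $\mathcal{L}_\infty$-space with the RNP whose projective tensor square contains $c_0$.
Their space is not reflexive.
To our knowledge, the following problem has remained open since then; we refer to the survey \cite{DFS06} for positive results.
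\begin{quote}
\emph{Does the projective tensor product of two reflexive Banach spaces have the Radon--Nikod\'ym property?}
\end{quote}

The answer is negative.
In fact, even uniform convexity of both factors puts no restriction at all on the separable complemented subspaces of the tensor product.
This is our main result:

\begin{thmx}[See Theorem~\ref{thm:main}]
\label{thm:A}
Let $2<p<\infty$.
There is a closed subspace $Y\subseteq\ell_p$ with the following property.
For every separable Banach space $E$, there is a closed subspace $X\subseteq\ell_p$ such that $E$ is isometric to a $1$-complemented subspace of $X\tensProj Y^*$.
\end{thmx}

One step of the proof has a parallel in \cite{GT16}.
There, a Banach space $E$ is recovered from a space of $E$-valued operators by forming a rank-one operator $\theta_{e,y}$ and evaluating it at a vector $y^*$ with $\langle y^*,y\rangle=1$.
The decisive point, \cite[Lemma~4.4]{GT16}, is that slicing a module projection in this way gives a result that does not depend on the pair $(y,y^*)$.
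We let $X$ act on $Y^*$ by $E$-valued operators, so that evaluation is a contraction $X\tensProj Y^*\to E$, and we look for a linear right inverse.
Using one pair for all $e\in E$ would put a copy of $E$ inside $X$.
We therefore give each member of a dense sequence in the unit ball of $E$ its own families of pairs.
This keeps $X$ inside $\ell_p$, but it destroys linearity.

Linearity is restored by another independence statement, Lemma~\ref{lma:independence}: after averaging, the lift of a vector is asymptotically independent of the choices made.
No module structure is available to enforce this.
Its role is taken over by Enflo's method of averaged traces, \cite{Enf73}, in the probabilistic form given to it by Davie, \cite{Dav73}.
For one-dimensional $E$, our argument is essentially their construction of a space without the approximation property.
What is new is a norm that forces the averaged traces to satisfy the linear relations that hold in $E$, and no others.

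Taking $E=C[0,1]$, we get:

\begin{corx}[See Corollary~\ref{cor:universal}]
\label{cor:B}
For $2<p<\infty$, there is a closed subspace $W\subseteq\ell_p$ such that $W\tensProj W^*$ contains an isometric copy of every separable Banach space.
In particular, $W\tensProj W^*$ fails the RNP, is not weakly sequentially complete, and is not complemented in its bidual.
\end{corx}

If $W$ is reflexive and has the approximation property, then $\Bdd(W)$ is the bidual of the algebra of compact operators.
The two uniqueness theorems quoted above show that, in general, there is no substitute for this description:

\begin{corx}[See Corollary~\ref{cor:notBidual}]
\label{cor:C}
For $W$ as in Corollary~\ref{cor:B}, the algebra $\Bdd(W)$ is not isomorphic to the bidual of any Banach algebra, with either Arens product, and it is not isometric to the bidual of any Banach space.
\end{corx}

Our method also applies to two questions in which the approximation property is no obstacle.
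The first concerns cotype.
Pisier, \cite{Pis92}, proved that $L_p\tensProj L_q$ has finite cotype for $2\leq p,q<\infty$, while Bri\"et, Naor and Regev, \cite{BNR12}, proved that $\ell_{p_1}\tensProj\ell_{p_2}\tensProj\ell_{p_3}$ does not if $\sum_k 1/p_k\leq 1$.
The examples in \cite{BP83,BNR12} leave open the case of two superreflexive factors.
The second concerns Grothendieck spaces, that is, spaces in whose dual every \weakStar{} null sequence is weakly null.
Reflexive spaces $W$ for which $\Bdd(W)$ is not a Grothendieck space were found in \cite{Kan13,BKL19}.
They are not superreflexive, and the superreflexive case is among the problems discussed in \cite{GK21}.

\begin{thmx}[See Theorem~\ref{thm:cotype}]
\label{thm:D}
For $2<p<\infty$, there is a closed subspace $W\subseteq\ell_p$ with the metric approximation property such that $W\tensProj W^*$ does not have finite cotype and $\Bdd(W)$ is not a Grothendieck space.
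\end{thmx}

\subsection*{Notation}

The scalar field $\KK$ may be real or complex.
We write $\Bdd(X,Y)$ for the space of bounded linear operators from $X$ to $Y$, abbreviated to $\Bdd(X)$ if $X=Y$, and $S^\tr$ for the transpose of an operator $S$.
The closed unit ball of $X$ is $B_X$.
A \emph{contraction} is a linear map of norm at most one, and a subspace is \emph{$1$-complemented} if it is the range of a contractive projection.
We fix $p\in(2,\infty)$ and set $\gamma=1-2/p>0$.
The classical theorems of Auerbach, Banach--Mazur, Phillips and Sobczyk are used as in \cite{AK16}.

\section{Preliminaries}

\subsection{Rank-one operators and evaluations}

Let $E$, $X$ and $Y$ be Banach spaces, with $Y$ reflexive.

\begin{pgr}
\label{pgr:tensor}
\emph{Tensor products.}
The dual of the projective tensor product $X\tensProj Y^*$ is isometrically identified with $\Bdd(X,Y)$ by
\[
\langle S,x\otimes y^*\rangle=\langle y^*,Sx\rangle.
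\]
If $X_0\subseteq X$ and $Z_0\subseteq Z$ are $1$-complemented, then $X_0\tensProj Z_0$ is isometrically a $1$-complemented subspace of $X\tensProj Z$.
See \cite[Chapter~2]{Rya02} for both facts.
\end{pgr}

\begin{pgr}
\label{pgr:evaluation}
\emph{Evaluation maps.}
For $e\in E$ and $y\in Y$, let $\theta_{e,y}\in\Bdd(Y^*,E)$ be the operator $y^*\mapsto\langle y^*,y\rangle e$.
Every contraction $\Theta\colon X\to\Bdd(Y^*,E)$ induces a contraction
\[
\ev_\Theta\colon X\tensProj Y^*\to E,\qquad \ev_\Theta(x\otimes y^*)=\Theta(x)y^*.
\]
If $\Theta(x)=\theta_{e,y}$ and $\langle y^*,y\rangle=1$, then $x\otimes y^*$ is a lift of $e$, in the sense that $\ev_\Theta(x\otimes y^*)=e$.
\end{pgr}

The following terminology keeps track of infinitely many lifts of each vector.

\begin{dfn}
\label{dfn:filling}
A sequence $(e_i)_{i\geq1}$ in $B_E$ is \emph{filling} if there are finite-dimensional subspaces $F_1\subseteq F_2\subseteq\cdots$ of $E$ whose union is dense in $E$ and contains every $e_i$, and such that $\{e_i:e_i\in F_k\}$ is dense in $B_{F_k}$ for each $k$.
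Every separable Banach space has a filling sequence.

Set $I=\{(n,i):1\leq i\leq n\}$.
For $\nu=(n,i)\in I$, we call $n$ the \emph{level} of $\nu$, and we write $e_\nu=e_i$.
Let $I_n$ be the set of indices of level $n$ or $n+1$.
A \emph{relation on $I_n$} is a family of scalars $a=(a_\nu)_{\nu\in I_n}$ with $\sum_\nu a_\nu e_\nu=0$.
We write $\|a\|_1=\sum_\nu|a_\nu|$.
\end{dfn}

\begin{prp}
\label{prp:criterion}
Let $(e_i)_{i\geq 1}$ be a filling sequence in $E$, let $Z$ be a Banach space, and let $m\colon Z\to E$ be a contraction.
Suppose that $(\tau_\nu)_{\nu\in I}$ is a family in $Z$, and that $(\varepsilon_n)_{n\geq 1}$ is a summable sequence, such that:
\begin{enumerate}
\item
$m(\tau_\nu)=e_\nu$ for all $\nu\in I$.
\item
$\limsup_n\|\tau_{(n,i)}\|\leq1$ for all $i$.
\item
$\big\|\sum_{\nu\in I_n}a_\nu\tau_\nu\big\|\leq\varepsilon_n\|a\|_1$ for all $n$ and every relation $a$ on $I_n$.
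\end{enumerate}
Then there is a linear isometry $j\colon E\to Z$ with $m\circ j=\id_E$ and $j(e_i)=\lim_n\tau_{(n,i)}$ for all $i$.
In particular, $j(E)$ is $1$-complemented in $Z$.
\end{prp}
\begin{proof}
Since $e_{(n,i)}=e_{(n+1,i)}$, condition~(3) gives $\|\tau_{(n,i)}-\tau_{(n+1,i)}\|\leq2\varepsilon_n$ for $n\geq i$.
Hence $u_i=\lim_n\tau_{(n,i)}$ exists.
By~(1) and~(2), we have $m(u_i)=e_i$ and $\|u_i\|\leq1$.

Suppose that $\sum_{i\leq k}a_ie_i=0$.
Applying~(3) for $n\geq k$, we get
\[
\Big\|\sum_{i\leq k}a_iu_i\Big\|
=\lim_n\Big\|\sum_{i\leq k}a_i\tau_{(n,i)}\Big\|
\leq\lim_n\varepsilon_n\sum_{i\leq k}|a_i|=0.
\]
Thus $e_i\mapsto u_i$ extends to a linear map $j$ on the span of the $e_i$, which is $\bigcup_kF_k$.
The restriction of $j$ to $F_k$ is continuous, because $F_k$ is finite-dimensional, and it sends a dense subset of $B_{F_k}$ into $B_Z$.
Therefore $j$ is a contraction, and it extends to $E$.
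By continuity, $m\circ j=\id_E$.
It follows that $j$ is isometric and that $j\circ m$ is a contractive projection onto $j(E)$.
\end{proof}

\subsection{Concentration on the sphere}

We need one probabilistic fact, L\'evy's inequality; see \cite[Theorem~5.1.4]{Ver18}.

\begin{thm}
\label{thm:Levy}
There is an absolute constant $c>0$ with the following property.
If $g$ is uniformly distributed on the Euclidean unit sphere of $\RR^N$, and if $f$ is a real, $2$-Lipschitz function on that sphere, then
\[
\mathbb{P}\big(|f(g)-\mathbb{E}f(g)|>t\big)\leq2\exp(-cNt^2)\qquad(t>0).
\]
\end{thm}

\section{The space \texorpdfstring{$Y$}{Y}}
\label{sec:Y}

In this section, we construct the space $Y$ of Theorem~\ref{thm:A}.
It is a variant of Davie's space, \cite{Dav73}, built from Euclidean blocks indexed by $I$.
Consecutive levels are tied together by orthonormal bases in general position, which are provided by Lemma~\ref{lma:flat}.
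Nothing in this section depends on $E$.

\begin{pgr}
\label{pgr:blocks}
\emph{The blocks.}
For $\nu\in I$ of level $n$, set $d_\nu=2^n$ and $H_\nu=\KK^{d_\nu}$, and let $\cB_\nu$ be the standard basis of $H_\nu$.
Let $\cD$ be the algebraic direct sum of all the $H_\nu$, with coordinate projections $P_\nu\colon\cD\to H_\nu$ and with basis
\[
\cG_0=\bigcup_{\nu\in I}\cB_\nu.
\]
We write $\|\cdot\|_2$ for the Euclidean norm on $\cD$, and $(x|y)$ for the symmetric bilinear form for which $\cG_0$ is orthonormal.
A vector is \emph{real} if all its coordinates are.
If $y$ is real, then $(x|y)$ is the usual inner product of $x$ with $y$.

For $n\geq1$, set
\[
K_n=\bigoplus_{\nu\in I_n}H_\nu\andSep N_n=\dim K_n=(3n+2)2^n.
\]
The spaces $K_n$ and $K_l$ are orthogonal whenever $|n-l|\geq2$.
\end{pgr}

\begin{lma}
\label{lma:flat}
There exist $C\geq1$ and, for each $n\geq1$, an orthonormal basis $\cG_n$ of $K_n$ consisting of real vectors, such that $\cG_0,\cG_1,\ldots$ are pairwise disjoint and the following holds with $\delta_n=C2^{-n/3}$.
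For all $n\geq1$, $g\in\cG_n$ and $\nu\in I_n$:
\begin{enumerate}
\item
$\big|(P_\nu g|g)-d_\nu/N_n\big|\leq\delta_n$.
\item
$|(P_\nu g|h)|\leq\delta_n$ for every $h\in\bigcup_{l\geq0}\cG_l$ with $h\neq g$.
\end{enumerate}
\end{lma}
\begin{proof}
We may work over $\RR$.
Choose the bases independently, taking $\cG_n$ to be the image of the standard basis of $K_n$ under a Haar distributed orthogonal map.
Almost surely, $\cG_0,\cG_1,\ldots$ are pairwise disjoint.

Each vector $g$ of $\cG_n$ is uniformly distributed on the sphere of $K_n$.
On that sphere, $g\mapsto(P_\nu g|g)=\|P_\nu g\|_2^2$ is $2$-Lipschitz and has mean $d_\nu/N_n$.

For~(2), we condition on $h$.
If $h\in\cG_l$ with $l\neq n$, then $g$ is still uniformly distributed on the sphere of $K_n$.
If $h$ is another vector of $\cG_n$, then $g$ is uniformly distributed on the sphere of $K_n\cap h^\perp$.
In both cases, the function $g\mapsto(P_\nu g|h)$ is linear and $1$-Lipschitz, and it has mean zero.

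All these spheres lie in spaces of dimension at least $2^n$.
By Theorem~\ref{thm:Levy}, each of the quantities in~(1) and~(2) exceeds $2^{-n/3}$ with probability at most $2\exp(-c2^{n/3})$.
In~(2), only the vectors $h$ in $\cG_0\cap K_n$, $\cG_n$, $\cG_{n+1}$ and (for $n\geq2$) $\cG_{n-1}$ can give a nonzero value.
Hence there are $O(n^34^n)$ quantities to consider for a given $n$.

Since $\sum_nn^34^n\exp(-c2^{n/3})<\infty$, the Borel--Cantelli lemma yields a choice of bases for which~(1) and~(2) hold with the bound $2^{-n/3}$ for all sufficiently large $n$.
The quantities never exceed $1$, so a suitable $C$ takes care of the remaining $n$.
\end{proof}

We fix such bases for the rest of the paper.

\begin{dfn}
\label{dfn:Y}
For $x\in\cD$ and $l\geq0$, set
\[
|x|_l=\Big(\sum_{h\in\cG_l}|(x|h)|^p\Big)^{1/p}.
\]
We define $Y$ as the completion of $\cD$ in the norm
\[
\|y\|_Y=\Big(\sum_{l\geq0}|y|_l^p\Big)^{1/p}.
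\]
\end{dfn}

For each $y\in\cD$, only finitely many of the numbers $(y|h)$ are nonzero.
The map $y\mapsto((y|h))_h$ identifies $Y$ isometrically with a closed subspace of $\ell_p$.

\begin{pgr}
\label{pgr:functionals}
\emph{Functionals on $Y$.}
For $v\in\cD$, the functional $(\,\cdot\,|v)$ is a finite linear combination of coordinate functionals, so it extends to an element $v^\flat\in Y^*$.
The map $v\mapsto v^\flat$ is linear, and
\[
\|h^\flat\|\leq1\qquad\text{for all } l\geq0 \text{ and } h\in\cG_l.
\]
\end{pgr}

The next lemma is the only place where we use that $p>2$ in an essential way.

\begin{lma}
\label{lma:small}
Let $x\in\cD$, let $l\geq0$, and let $\delta>0$.
If $\|x\|_2\leq1$ and $|(x|h)|\leq\delta$ for all $h\in\cG_l$, then $|x|_l\leq\delta^\gamma$.
\end{lma}
\begin{proof}
By Bessel's inequality, $|x|_l^p\leq\delta^{p-2}\sum_{h\in\cG_l}|(x|h)|^2\leq\delta^{p-2}$.
\end{proof}

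\section{Complementation of \texorpdfstring{$E$ in $X\tensProj Y^*$}{E in the tensor product}}
\label{sec:compl}

This section contains the proof of Theorem~\ref{thm:A}.
We first define $X$, together with a contraction $\Theta\colon X\to\Bdd(Y^*,E)$ under which the vectors of the block $H_\nu$ become rank-one operators with values in $\KK e_\nu$.
We then check that the averaged lifts of the vectors $e_\nu$ satisfy the hypotheses of Proposition~\ref{prp:criterion}.

Throughout this section, $E$ is a separable Banach space with a filling sequence $(e_i)_{i\geq1}$.

\begin{pgr}
\label{pgr:T}
\emph{The operators $T_{e^*}$.}
For $e^*\in E^*$, define $T_{e^*}\colon\cD\to\cD$ by
\[
T_{e^*}x=\sum_{\nu\in I}\langle e^*,e_\nu\rangle P_\nu x.
\]
This operator depends linearly on $e^*$ and leaves every $K_n$ invariant.
For $l\geq1$ and $g\in\cG_l$, the number $(T_{e^*}x|g)$ depends only on $x$, $g$ and the restriction of $e^*$ to $E_l=\operatorname{span}\{e_1,\ldots,e_{l+1}\}$.

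For $l\geq1$, take an Auerbach basis of $E_l$, and let $\Phi_l\subseteq B_{E^*}$ consist of norm-preserving extensions of its biorthogonal functionals.
Then $\Phi_l$ has at most $l+1$ elements, and every $e^*\in B_{E^*}$ agrees on $E_l$ with a sum $\sum_{\varphi\in\Phi_l}c_\varphi\varphi$ in which $|c_\varphi|\leq1$ for all $\varphi$.
\end{pgr}

\begin{dfn}
\label{dfn:X}
We define $X$ as the completion of $\cD$ in the norm
\[
\|x\|_X=\Big(|x|_0^p+\sum_{l\geq1}(l+1)^p\sum_{\varphi\in\Phi_l}|T_\varphi x|_l^p\Big)^{1/p}.
\]
\end{dfn}

Like the norm of $Y$, this is the $\ell_p$-norm of a countable family of linear functionals, only finitely many of which are nonzero at a given $x\in\cD$.
Hence $X$ is isometric to a closed subspace of $\ell_p$.

\begin{lma}
\label{lma:Theta}
We have $\|T_{e^*}x\|_Y\leq\|x\|_X$ for all $x\in\cD$ and $e^*\in B_{E^*}$.
Consequently, the formula
\[
\Theta(x)=\sum_{\nu\in I}\theta_{e_\nu,P_\nu x}\qquad(x\in\cD)
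\]
defines a contraction $\Theta\colon X\to\Bdd(Y^*,E)$.
\end{lma}
\begin{proof}
Since $T_{e^*}$ multiplies each coordinate by a scalar of modulus at most one, we have $|T_{e^*}x|_0\leq|x|_0$.
For $l\geq1$, the choice of $\Phi_l$ gives
\[
|T_{e^*}x|_l
\leq\sum_{\varphi\in\Phi_l}|T_\varphi x|_l
\leq(l+1)\Big(\sum_{\varphi\in\Phi_l}|T_\varphi x|_l^p\Big)^{1/p}.
\]
Taking $p$-th powers and summing over $l$ proves the first statement.
The second one follows from it, because $\langle e^*,\Theta(x)y^*\rangle=\langle y^*,T_{e^*}x\rangle$ for all $y^*\in Y^*$.
\end{proof}

Next, we estimate the norms of two kinds of vectors in $X$.

\begin{lma}
\label{lma:basis}
Let $\nu\in I$ have level $n\geq2$, and let $b\in\cB_\nu$.
Then
\[
\|b\|_X^p\leq1+2(n+1)^{p+1}\delta_{n-1}^{\gamma p}.
\]
The right-hand side tends to $1$ as $n\to\infty$.
\end{lma}
\begin{proof}
We have $|b|_0=1$.
Let $l\geq1$ and $\varphi\in\Phi_l$.
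Then $T_\varphi b=\langle\varphi,e_\nu\rangle b$, so $|T_\varphi b|_l\leq|b|_l$, and $|b|_l=0$ unless $l\in\{n-1,n\}$.
For these two values of $l$ we have $\nu\in I_l$, and Lemma~\ref{lma:flat}(2) gives
\[
|(b|g)|=|(P_\nu g|b)|\leq\delta_l\leq\delta_{n-1}\qquad(g\in\cG_l).
\]
Hence $|b|_l\leq\delta_{n-1}^\gamma$ by Lemma~\ref{lma:small}.
The estimate now follows from Definition~\ref{dfn:X}.
The last statement holds because $\delta_n$ decays geometrically.
\end{proof}

\begin{lma}
\label{lma:relation}
Let $n\geq1$, and let $a$ be a relation on $I_n$ with $\|a\|_1\leq1$.
Set
\[
D_a=\sum_{\nu\in I_n}\frac{2^n}{d_\nu}\,a_\nu P_\nu.
\]
Then $\|D_ag\|_X\leq2(n+2)^2\delta_n^\gamma$ for every $g\in\cG_n$.
\end{lma}
\begin{proof}
Set $x=D_ag$.
Since $2^n/d_\nu\leq1$ for $\nu\in I_n$, we have $\|x\|_2\leq1$, and Lemma~\ref{lma:flat}(2) gives $|(x|b)|\leq\delta_n$ for all $b\in\cG_0$.
Thus $|x|_0\leq\delta_n^\gamma$ by Lemma~\ref{lma:small}.

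Let $\varphi\in B_{E^*}$.
Then
\[
T_\varphi x=\sum_{\nu\in I_n}s_\nu P_\nu g,\qquad\text{where } s_\nu=\frac{2^n}{d_\nu}\,a_\nu\langle\varphi,e_\nu\rangle.
\]
We have $\sum_\nu|s_\nu|\leq1$, and in particular $\|T_\varphi x\|_2\leq1$.
Because $a$ is a relation, we also have
\begin{equation}
\label{eq:traceless}
\sum_{\nu\in I_n}s_\nu d_\nu=2^n\Big\langle\varphi,\sum_{\nu\in I_n}a_\nu e_\nu\Big\rangle=0.
\end{equation}

We claim that $|(T_\varphi x|h)|\leq\delta_n$ for every $h\in\bigcup_l\cG_l$.
For $h\neq g$, this follows from Lemma~\ref{lma:flat}(2).
For $h=g$, we use \eqref{eq:traceless} at the first step and Lemma~\ref{lma:flat}(1) at the second, and obtain
\[
|(T_\varphi x|g)|
=\Big|\sum_{\nu\in I_n}s_\nu\Big((P_\nu g|g)-\frac{d_\nu}{N_n}\Big)\Big|
\leq\delta_n.
\]
This proves the claim, and Lemma~\ref{lma:small} gives $|T_\varphi x|_l\leq\delta_n^\gamma$ for all $l$.

Since $T_\varphi x\in K_n$, we have $|T_\varphi x|_l=0$ for all $l\geq1$ with $|l-n|\geq2$.
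At most three values of $l\geq1$ remain, and each of them satisfies $l+1\leq n+2$.
Therefore
\[
\|x\|_X^p\leq\big(1+3(n+2)^{p+1}\big)\delta_n^{\gamma p}\leq4(n+2)^{p+1}\delta_n^{\gamma p}.
\]
As $p>2$, taking $p$-th roots gives the stated bound.
\end{proof}

\begin{dfn}
\label{dfn:tau}
For $\nu\in I$, we define the \emph{averaged lift} of $e_\nu$ as
\[
\tau_\nu=\frac1{d_\nu}\sum_{b\in\cB_\nu}b\otimes b^\flat\ \in\ X\tensProj Y^*.
\]
For $n\geq1$, we set $\varepsilon_n=6(n+2)^3\delta_n^\gamma$.
Note that $\sum_n\varepsilon_n<\infty$.
\end{dfn}

Part~(3) of the following lemma is the independence statement announced in the introduction.
It says that two ways of writing a vector as a combination of the $e_\nu$, with $\nu\in I_n$, give almost the same lift.

\begin{lma}
\label{lma:independence}
The averaged lifts have the following properties:
\begin{enumerate}
\item
$\ev_\Theta(\tau_\nu)=e_\nu$ for all $\nu\in I$.
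\item
$\limsup_n\|\tau_{(n,i)}\|\leq1$ for all $i$.
\item
$\big\|\sum_{\nu\in I_n}a_\nu\tau_\nu\big\|\leq\varepsilon_n\|a\|_1$ for all $n$ and every relation $a$ on $I_n$.
\end{enumerate}
\end{lma}
\begin{proof}
(1).
For $b\in\cB_\nu$, we have $\Theta(b)=\theta_{e_\nu,b}$ and $\langle b^\flat,b\rangle=1$.
Thus $\tau_\nu$ is an average of lifts of $e_\nu$; see Paragraph~\ref{pgr:evaluation}.

(2).
By Paragraph~\ref{pgr:functionals}, we have $\|\tau_\nu\|\leq\max_{b\in\cB_\nu}\|b\|_X$.
Now apply Lemma~\ref{lma:basis}.

(3).
We may assume that $\|a\|_1=1$.
The tensor $\sum_hh\otimes h\in K_n\otimes K_n$ is the same for all real orthonormal bases of $K_n$.
Comparing the standard basis with $\cG_n$, and applying $D_a$ in the first factor and $v\mapsto v^\flat$ in the second, we get
\begin{equation}
\label{eq:twoBases}
\sum_{\nu\in I_n}a_\nu\tau_\nu
=2^{-n}\sum_{b\in\cG_0\cap K_n}D_ab\otimes b^\flat
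=2^{-n}\sum_{g\in\cG_n}D_ag\otimes g^\flat.
\end{equation}
The last sum has $N_n=(3n+2)2^n$ terms, and $\|g^\flat\|\leq1$ for each $g$.
By Lemma~\ref{lma:relation}, the norm of \eqref{eq:twoBases} is at most $2(3n+2)(n+2)^2\delta_n^\gamma\leq\varepsilon_n$.
\end{proof}

We can now prove the main result.

\begin{thm}
\label{thm:main}
Let $Y\subseteq\ell_p$ be as in Definition~\ref{dfn:Y}, let $E$ be a separable Banach space, and let $X\subseteq\ell_p$ be as in Definition~\ref{dfn:X}.
Then there is a linear isometry $j\colon E\to X\tensProj Y^*$ with $\ev_\Theta\circ j=\id_E$.
Moreover:
\begin{enumerate}
\item
$j(E)$ is $1$-complemented in $X\tensProj Y^*$.
\item
$E^*$ is isometric to the range of a \weakStar{} continuous, contractive projection on $\Bdd(X,Y)$.
\item
$\langle S,j(e)\rangle=0$ for every $e\in E$ and every compact operator $S\colon X\to Y$.
\end{enumerate}
\end{thm}
\begin{proof}
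By Lemmas~\ref{lma:Theta} and~\ref{lma:independence}, Proposition~\ref{prp:criterion} applies with $Z=X\tensProj Y^*$ and $m=\ev_\Theta$.
This gives $j$ and proves~(1).
The transposes $\ev_\Theta^\tr$ and $j^\tr$ are contractions with $j^\tr\circ\ev_\Theta^\tr=\id_{E^*}$, so $\ev_\Theta^\tr\circ j^\tr$ is a projection as in~(2).

Let us prove~(3).
For $y\in Y$, we have $\sum_{b\in\cG_0}|\langle b^\flat,y\rangle|^p\leq\|y\|_Y^p$.
Hence the contractive functionals $b^\flat$ tend to zero pointwise, and therefore uniformly on compact sets, as the level of $b$ tends to infinity.
By Lemma~\ref{lma:basis}, the set $\cG_0$ is bounded in $X$, so its image under $S$ is relatively compact.
Thus
\[
\langle S,j(e_i)\rangle
=\lim_n2^{-n}\sum_{b\in\cB_{(n,i)}}\langle b^\flat,Sb\rangle=0
\]
for all $i$.
The vectors $e_i$ span a dense subspace of $E$, and~(3) follows.
\end{proof}

\section{The predual of \texorpdfstring{$\Bdd(W)$ for $W\subseteq\ell_p$}{L(W) for subspaces W of lp}}
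\label{sec:predual}

We now pass from two spaces to one, and deduce Corollaries~\ref{cor:B} and~\ref{cor:C}.
Afterwards, we run the estimates of Section~\ref{sec:compl} inside a single $K_n$, which yields Theorem~\ref{thm:D}.

\begin{cor}
\label{cor:universal}
For every separable Banach space $E$, there is a closed subspace $W\subseteq\ell_p$ such that $E$ is isometric to a $1$-complemented subspace of $W\tensProj W^*$.

For $E=C[0,1]$, the space $W\tensProj W^*$ contains an isometric copy of every separable Banach space.
It fails the RNP, is not weakly sequentially complete, and is not complemented in its bidual.
\end{cor}
\begin{proof}
Let $X$ and $Y$ be as in Theorem~\ref{thm:main}, and set $W=X\oplus_pY\subseteq\ell_p$.
Then $X$ is $1$-complemented in $W$, and $Y^*$ is $1$-complemented in $W^*$.
The first statement follows from Paragraph~\ref{pgr:tensor}.

For $E=C[0,1]$, universality follows from the Banach--Mazur theorem.
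In particular, $W\tensProj W^*$ contains $c_0$, which rules out the RNP and weak sequential completeness.
Since $W\tensProj W^*$ is separable, this copy of $c_0$ is complemented, by Sobczyk's theorem.
If $W\tensProj W^*$ were complemented in its bidual, then so would be $c_0$, contradicting Phillips' theorem.
\end{proof}

The same proof, applied to the uniformly convex space $V=X\oplus_2Y^*$, shows that $E$ is also $1$-complemented in the tensor square $V\tensProj V$.

\begin{cor}
\label{cor:notBidual}
Let $W$ be the space obtained in Corollary~\ref{cor:universal} for $E=C[0,1]$.
Then:
\begin{enumerate}
\item
There is no Banach algebra $A$ such that $\Bdd(W)$ is isomorphic, as a Banach algebra, to $A^{**}$ with one of the Arens products.
\item
$\Bdd(W)$ is not isometric to the bidual of a Banach space.
\end{enumerate}
\end{cor}
\begin{proof}
Dual spaces are complemented in their biduals, so $W\tensProj W^*$ is not isomorphic to a dual space.

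(1).
We use \cite[Corollary~6.5]{GT16}: if $Z$ is reflexive, and if $B$ is a Banach algebra with a predual for which all right multiplications are \weakStar{} continuous, then every Banach algebra isomorphism $\Bdd(Z)\to B$ is a \weakStar{} homeomorphism.
The predual of $B$ is then isomorphic to $Z\tensProj Z^*$.

Right multiplications in $A^{**}$ are \weakStar{} continuous for the first Arens product.
An isomorphism with $\Bdd(W)$ would therefore give $W\tensProj W^*\cong A^*$, which is impossible.
For the second Arens product, we pass to opposite algebras.
This turns the second product of $A^{**}$ into the first product of $(A^{\mathrm{op}})^{**}$, and turns $\Bdd(W)$ into $\Bdd(W^*)$.
Since $W^*\tensProj W^{**}\cong W\tensProj W^*$, the same contradiction results.

(2).
By \cite[Proposition~5.10]{GS88}, every isometric predual of $\Bdd(W)$ is isometric to $W\tensProj W^*$, and hence is not a dual space.
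\end{proof}

For the next result, we take $E=c_0$, with a filling sequence for which $F_k=\ell_\infty^k$ is the span of the first $k$ unit vectors.
We let $X_n$ and $Y_n$ denote the space $K_n$ with the norms $\|\cdot\|_X$ and $\|\cdot\|_Y$, respectively.
Both are isometric to finite-dimensional subspaces of $\ell_p$.

\begin{lma}
\label{lma:local}
Let $k\geq1$.
For all sufficiently large $n$, there are linear maps
\[
j_n\colon\ell_\infty^k\to X_n\tensProj Y_n^*\andSep m_n\colon X_n\tensProj Y_n^*\to\ell_\infty^k
\]
with $m_n\circ j_n=\id$, $\|j_n\|\leq3$ and $\|m_n\|\leq1$.
\end{lma}
\begin{proof}
For $\nu\in I_n$, let $\sigma_\nu\in X_n\tensProj Y_n^*$ be given by the formula for $\tau_\nu$, with the functionals restricted to $Y_n$.
The bounds in parts~(2) and~(3) of Lemma~\ref{lma:independence} came from representations whose first factors lie in $K_n$, and restriction does not increase the norm of a functional.
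Hence, with norms computed in $X_n\tensProj Y_n^*$, we have
\begin{equation}
\label{eq:local}
\limsup_n\|\sigma_{(n,i)}\|\leq1\andSep
\Big\|\sum_{\nu\in I_n}a_\nu\sigma_\nu\Big\|\leq\varepsilon_n\|a\|_1
\end{equation}
for all $i$ and all relations $a$ on $I_n$.

The operators $T_{e^*}$ leave $K_n$ invariant, so the formula in Lemma~\ref{lma:Theta} also defines a contraction $X_n\to\Bdd(Y_n^*,c_0)$.
Let $m_n$ be the associated evaluation map, followed by the coordinate projection $c_0\to\ell_\infty^k$.
Then $\|m_n\|\leq1$, and $m_n(\sigma_{(n,i)})=e_i$ whenever $i\leq n$ and $e_i\in\ell_\infty^k$.

Choose a finite set $J$ such that $\{e_i:i\in J\}$ is a $\frac12$-net in the unit ball of $\ell_\infty^k$.
This net spans $\ell_\infty^k$, so there is $J_0\subseteq J$ such that $(e_i)_{i\in J_0}$ is a basis.
For $n\geq\max J$, define $j_n$ by $j_n(e_i)=\sigma_{(n,i)}$ for $i\in J_0$.
Then $m_n\circ j_n=\id$.

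For $i\in J$, the expansion of $e_i$ in this basis gives a relation whose coefficients do not depend on $n$.
By \eqref{eq:local}, we get $\|j_n(e_i)-\sigma_{(n,i)}\|\to0$, and hence $\limsup_n\|j_n(e_i)\|\leq1$.
Finally, the net property gives $\|j_n\|\leq2\max_{i\in J}\|j_n(e_i)\|$, which is at most $3$ for large $n$.
\end{proof}

\begin{thm}
\label{thm:cotype}
There is a closed subspace $W\subseteq\ell_p$, which is an $\ell_p$-sum of finite-dimensional spaces and thus has the metric approximation property, such that:
\begin{enumerate}
\item
$W\tensProj W^*$ contains the spaces $\ell_\infty^k$ uniformly, and so does not have finite cotype.
\item
$\Bdd(W)$ contains a complemented copy of $\ell_1$, and so is not a Grothendieck space.
\end{enumerate}
\end{thm}
\begin{proof}
For each $k$, choose $n_k$ for which Lemma~\ref{lma:local} applies, and set
\[
W=\Big(\bigoplus_{k\geq1}\big(X_{n_k}\oplus_pY_{n_k}\big)\Big)_{\ell_p}.
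\]

(1).
By Paragraph~\ref{pgr:tensor}, the space $W\tensProj W^*$ contains each $X_{n_k}\tensProj Y_{n_k}^*$ isometrically, and the latter contains a $3$-isomorphic copy of $\ell_\infty^k$.

(2).
We follow the argument of \cite{Kan13}.
A bounded sequence of operators $S_k\colon X_{n_k}\to Y_{n_k}$ defines the operator $(x_k,y_k)_k\mapsto(0,S_kx_k)_k$ on $W$, whose norm is $\sup_k\|S_k\|$.
Taking the corresponding corners of an operator on $W$ is a contractive left inverse of this embedding.
Hence the $\ell_\infty$-sum of the spaces $\Bdd(X_{n_k},Y_{n_k})$ is complemented in $\Bdd(W)$.

Transposing the maps in Lemma~\ref{lma:local}, we deduce that $(\bigoplus_k\ell_1^k)_{\ell_\infty}$ is isomorphic to a complemented subspace of $\Bdd(W)$.
As observed by Johnson, \cite{Joh72}, this sum contains a complemented copy of $\ell_1$.
Indeed, one sends a vector of $\ell_1$ to the sequence of its truncations, and a contractive left inverse is given by coordinatewise limits along a free ultrafilter.
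Finally, complemented subspaces of Grothendieck spaces are Grothendieck spaces, and $\ell_1$ is not one.
\end{proof}

We close by indicating the limits of these results.

\begin{rmk}
\label{rmk:sharp}
Theorem~\ref{thm:A} is false for $p=2$, since the trace class operators have the RNP.
More generally, if $E$ fails the RNP, then the theorem of Diestel and Uhl forces both $X$ and $Y$ to fail the approximation property.
Part~(3) of Theorem~\ref{thm:main} shows where the copy of $E$ is located: it consists of tensors that induce the zero operator.

While $Y$ does not depend on $E$, the space $X$ has to.
Indeed, by \cite{JS76}, no separable Banach space contains complemented copies of all separable Banach spaces.
\end{rmk}

\begin{rmk}
Our spaces are specially constructed subspaces of $\ell_p$.
Theorem~\ref{thm:cotype} does not decide whether $\ell_p\tensProj\ell_p^*$ has finite cotype, nor whether $\Bdd(\ell_p)$ is a Grothendieck space.
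\end{rmk}

\end{document}
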